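\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stable solutions and Ricci curvature]{Stable solutions to semilinear equations under a lower bound on the Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
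This article deals with stable solutions of $-\Delta u=f(u)$ on a complete Riemannian manifold of dimension $n$, where $f$ is an arbitrary nonnegative $C^1$ function. For $n\leq9$ we prove an interior H\"older estimate that depends on the metric only through lower bounds for the Ricci curvature and for the volume of a unit ball. We also prove a Liouville theorem for solutions with slowly growing negative part, on manifolds with nonnegative Ricci curvature and Euclidean volume growth. The range $n\leq9$ is optimal in both results. On such manifolds, the Liouville property was known for bounded solutions up to dimension $4$.

When $n\leq5$, both results hold with no assumption on the volume. Whether this remains true for $6\leq n\leq9$ is left open.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of dimension $n\geq2$. Given an open set $\Omega\subset M$ and a nonnegative function $f\in C^1(\R)$, we study solutions $u\in C^2(\Omega)$ of
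\begin{equation}\label{eq}
-\Delta u=f(u)\qquad\text{in }\Omega.
\end{equation}
This is the Euler--Lagrange equation of $\int(\frac12\abs{\nabla u}^2-F(u))$, with $F'=f$. A solution is called \emph{stable} when
\begin{equation}\label{stability}
\int_\Omega f'(u)\xi^2\leq\int_\Omega\abs{\nabla\xi}^2
\end{equation}
for all Lipschitz functions $\xi$ with compact support in $\Omega$. Integrals are taken with respect to the Riemannian volume $\abs{\,\cdot\,}$, the symbol $\fint$ denotes an average, and $B_r(x)$ is a geodesic ball. We write $\Ric\geq-\kappa$ for $\Ric\geq-\kappa g$.

Harmonic functions are the simplest stable solutions, and their behavior is governed by the Ricci curvature. By the theorems of Yau \cite{Y} and of Cheng and Yau \cite{CY}, a lower Ricci bound is all that their interior gradient estimate requires, and they are constant if they are bounded below and $\Ric\geq0$. In $\R^n$, an interior estimate and a Liouville theorem are now available for the stable solutions of all the equations \eqref{eq}, provided $n\leq9$. The problem we address is whether these two results also need only a lower bound on the Ricci curvature.

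We answer this affirmatively for manifolds that are not collapsed, in the whole range $n\leq9$, and for all manifolds when $n\leq5$. Our method comes from the works of Cabr\'e \cite{C1} and Miraglio \cite{Mi} on the boundedness of stable solutions in Euclidean domains. It consists in writing stability in terms of the level sets of $u$, and then using the integration by parts behind Hardy's inequality on each level set.

\subsection{Available results}
We begin with the Euclidean space; see \cite{C3} for a recent survey. Cabr\'e \cite{C} obtained a priori bounds for $n\leq4$ from the geometric stability inequality of Sternberg and Zumbrun \cite{SZ}. He later gave a second proof \cite{C1} based on a Hardy inequality on the level sets, and Miraglio \cite{Mi} developed this approach for the $p$-Laplacian. The optimal range was reached by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS}, who showed that
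\begin{equation}\label{CFRS_estimate}
\norm{u}_{C^\alpha(B_{1/2})}\leq C\norm{u}_{L^1(B_1)}\qquad\text{if }f\geq0\text{ and }n\leq9.
\end{equation}
A quantitative proof is given in \cite{C2}. H\"older estimates for sign-changing $f$ are due to Peng, Zhang, and Zhou \cite{PZZ} for $n\leq5$ and to Huang, Zhou, and Zou \cite{HZZ} for $n\leq9$.

Concerning entire solutions with $f\geq0$, Dupaigne and Farina proved in \cite{DF1} that bounded stable solutions are constant if $n\leq4$. Building on \cite{CFRS}, they extended this in \cite{DF2} to $n\leq10$ and to solutions that are only bounded below.

Much less is known on manifolds. Farina, Sire, and Valdinoci \cite{FSV} found the Riemannian version of the Sternberg--Zumbrun inequality. Their work, together with that of Farina, Mari, and Valdinoci \cite{FMV}, shows that bounded stable solutions are constant if $f\geq0$, $\Ric\geq0$, and the volume of balls grows essentially no faster than $R^4$. This covers every manifold with $\Ric\geq0$ when $n\leq4$. However, it covers no manifold with Euclidean volume growth when $n\geq5$.

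As for regularity, Castorina and Sanch\'on \cite{CasSa} treated radial solutions on Riemannian models for $n\leq9$. Erneta \cite{E} proved \eqref{CFRS_estimate} for operators with variable coefficients. His theorem applies in each coordinate chart, with constants that involve the first derivatives of the metric. These are not controlled by lower bounds on the Ricci curvature and on the volume, since such bounds allow conical singularities to form. For the same reason, the estimate cannot be used at large scales on a general manifold with $\Ric\geq0$.

\subsection{New results and strategy of the proof}
Our first theorem is the a priori estimate. To our knowledge, it is the first one that reaches dimension $9$ under these geometric hypotheses.

\begin{theorem}\label{thm_holder}
Let $f\in C^1(\R)$ be nonnegative, let $\Ric\geq-1$ on $M$, and let $u$ be a stable solution of \eqref{eq} in a ball $B_1(o)$.
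\begin{itemize}
\item[(i)] If $n\leq9$ and $\abs{B_1(o)}\geq v>0$, then
\begin{equation}\label{holder}
\norm{u}_{C^\alpha(B_{1/2}(o))}\leq C\fint_{B_1(o)}\abs{u},
\end{equation}
where $\alpha>0$ depends only on $n$, and $C$ only on $n$ and $v$.
\item[(ii)] If $n\leq5$, then \eqref{holder} holds with $\alpha$ and $C$ depending only on $n$, whatever the volume of $B_1(o)$.
\end{itemize}
\end{theorem}

The second theorem concerns entire solutions.

\begin{theorem}\label{thm_liouville}
There exist $\alpha>0$ and $\e>0$, depending only on $n$, with the following property. Let $f\in C^1(\R)$ be nonnegative, let $\Ric\geq0$ on $M$, and let $u$ be a stable solution of \eqref{eq} in $M$ such that
\begin{equation}\label{growth}
u(x)\geq-C\big(1+\dist(x,o)\big)^\alpha\qquad\text{in }M
\end{equation}
for some $o\in M$ and some $C$. Then $u$ is constant in each of these cases:
\begin{itemize}
\item[(i)] $n\leq9$ and $\limsup_{R\to\infty}R^{\e-n}\abs{B_R(o)}>0$;
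\item[(ii)] $n\leq5$;
\item[(iii)] $n$ is arbitrary, $u$ is bounded below, and $\abs{B_R(o)}=O(R^k)$ as $R\to\infty$ for some $k<4+2/\sqrt{n-1}$.
\end{itemize}
\end{theorem}

\begin{remark}
The bound $n\leq9$ cannot be improved in either theorem. For $n\geq10$, the equation $-\Delta u=e^u$ has a smooth stable solution in $\R^n$ with $u+2\log\abs{x}$ bounded at infinity \cite{JL}. It satisfies \eqref{growth} for every $\alpha>0$, and the solutions $u(\lambda x)+2\log\lambda$ violate \eqref{holder} as $\lambda\to\infty$.

Two questions are not settled here. We do not know if the volume assumptions can be removed for $6\leq n\leq9$. We also do not know if the result of \cite{DF2} for $n=10$ and solutions bounded below extends to manifolds with $\Ric\geq0$ and Euclidean volume growth.
\end{remark}

Both theorems rest on the next proposition. It gives the decay of
\[
D(r)=D(x,r):=r^2\fint_{B_r(x)}\abs{\nabla u}^2,
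\]
up to a factor that measures how far the volume growth is from the Euclidean one. We omit the center of the balls when it is fixed.

\begin{proposition}\label{prop_decay}
Let $3\leq n\leq9$, let $f\in C^1(\R)$ be nonnegative, and assume that $\Ric\geq-\kappa$ with $0\leq\kappa R^2\leq1$. Let $u$ be a stable solution of \eqref{eq} in a neighborhood of $\overline{B}_R$. Then, for all $0<r\leq R$,
\begin{equation}\label{decay}
D(r)\leq C\Big(\frac rR\Big)^{2\beta}\left(\frac{\abs{B_r}/r^n}{\abs{B_R}/R^n}\right)^N D(R),
\end{equation}
where $C$, $\beta$, and $N$ are positive constants depending only on $n$.
\end{proposition}

To describe its proof, let us fix some notation. We set $w:=\abs{\nabla u}$ and, in $\{w>0\}$, $\nu:=\nabla u/w$. Integrals containing $\nu$ are always understood over $\{w>0\}$. We denote by $\nabla_T$, $\dive_T$, and $\tr_T$ the gradient, the divergence, and the trace along the level sets of $u$. The second fundamental form of the level sets is $A$, and $H=\dive\nu$ is their mean curvature. One has
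\begin{equation}\label{geometry}
\nabla_\nu\nu=\frac{\nabla_Tw}{w},\qquad
\abs{\nabla\nu}^2=\abs{A}^2+\frac{\abs{\nabla_Tw}^2}{w^2},\qquad
\Delta u=\partial_\nu w+wH.
\end{equation}
As in \cite{C1,Mi}, there are two geometric ingredients. The first one is the following form of stability.

\begin{theorem}[Sternberg, Zumbrun \cite{SZ}; Farina, Sire, Valdinoci \cite{FSV}]\label{thm_SZ}
Let $u$ be a stable solution of \eqref{eq}. Then, for every Lipschitz function $\eta$ with compact support in $\Omega$,
\begin{equation}\label{SZ}
\int w^2\big(\abs{\nabla\nu}^2+\Ric(\nu,\nu)\big)\eta^2\leq\int w^2\abs{\nabla\eta}^2.
\end{equation}
\end{theorem}

The second one is the identity
\begin{equation}\label{hardy}
\int w^2\Big\{\big(\dive_TX+\sca{X}{\nabla_\nu\nu}-H\sca{X}{\nu}\big)\psi^2+2\psi\sca{X}{\nabla_T\psi}\Big\}=0,
\end{equation}
valid for smooth vector fields $X$ and compactly supported Lipschitz functions $\psi$. It expresses the divergence theorem on all the level sets at once. In $\R^n$, with $X=x$, it is the identity from which the Hardy inequality of \cite{C1} follows through the Cauchy--Schwarz inequality. We skip this last step in order not to lose in the constants.

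We will combine \eqref{hardy} with \eqref{SZ} for $\eta=\sca{X}{\nu}\psi$, where $X$ is an approximate position vector field in the sense of Cheeger and Colding \cite{CC}. In $\R^n$, this gives back the inequality obtained in \cite{CFRS} from the test function $(x\cdot\nabla u)\psi$. On a manifold, the level sets become essential. Indeed, the error $E=\nabla X-\mathrm{Id}$ is small only in $L^2$. In the computation of \cite{CFRS} it would multiply the whole Hessian of $u$, whose component $\partial_\nu w$ is controlled only in $L^1$. In ours it multiplies $\nabla\nu$, which \eqref{SZ} controls in a weighted $L^2$ space.

A second difficulty is that the errors carry the weight $w^2$, which is not known to be bounded. Cutting off the region where $w$ is large would bring $\partial_\nu w$ back. Instead, we cut off with the function
\[
P:=\tfrac12w^2+F(u),
\]
familiar from Modica's gradient bound \cite{Mo}. By \eqref{geometry} and $H^2\leq(n-1)\abs{A}^2$,
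\begin{equation}\label{gradP}
\nabla P=w\nabla_Tw-w^2H\nu,\qquad\abs{\nabla P}\leq\sqrt{n-1}\,w^2\abs{\nabla\nu}
\end{equation}
in $\{w>0\}$, while $\nabla P=0$ in $\{w=0\}$. A bound of this type was used by Tonegawa \cite{To} for stable phase transitions. Here it also allows us to take powers of $P$ as test functions in \eqref{SZ}. This is what removes the volume assumption when $n\leq5$.

\section{Proof of the H\"older bounds}\label{sec_holder}

In this section we establish Proposition \ref{prop_decay} and then Theorem \ref{thm_holder}. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$, and a subscript indicates a further dependence. We write $n'=n/(n-1)$. The distance from the center of the balls is $d$, and $u_d:=\sca{\nabla u}{\nabla d}$. Our hypotheses on $u$ and $f$ are preserved if $u$ or the metric is multiplied by a positive constant.

We will use the following standard facts, valid if $\Ric\geq-\kappa$ and $0\leq\kappa r^2\leq10^4$.
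\begin{itemize}
\item[(F1)] (Bishop--Gromov.) Let $v_\kappa(t)$ be the volume of a ball of radius $t$ in the simply connected space form with $\Ric=-\kappa$. Then $\abs{B_t}/v_\kappa(t)$ is nonincreasing and at most $1$. In particular, $\abs{B_t}\geq c(t/r)^n\abs{B_r}$ for $t\leq r$.
\item[(F2)] (Poincar\'e inequalities \cite{Bu,MS}.) If $\overline\varphi$ is the mean of $\varphi$ in $B_r$, then
\[
\Big(\fint_{B_r}\abs{\varphi-\overline\varphi}^{n'}\Big)^{1/n'}\leq Cr\fint_{B_r}\abs{\nabla\varphi},\qquad
\fint_{B_r}\abs{\varphi-\overline\varphi}^2\leq Cr^2\fint_{B_r}\abs{\nabla\varphi}^2.
\]
\item[(F3)] (Mean value and weak Harnack inequalities \cite{SC,BB}.) Let $\varphi\geq0$ be locally Lipschitz in $B_{2r}$. If $\Delta\varphi\geq-2\kappa\varphi$ weakly, then $\sup_{B_r}\varphi\leq C\fint_{B_{2r}}\varphi$. If $\Delta\varphi\leq0$ weakly, then $\fint_{B_r}\varphi\leq C\inf_{B_r}\varphi$.
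\item[(F4)] (Cut-off functions \cite{CC}.) There exists $\varphi\in C_c^\infty(B_{3r/2})$ with $0\leq\varphi\leq1$, $\varphi=1$ in $B_r$, and $r\abs{\nabla\varphi}+r^2\abs{\Delta\varphi}\leq C$.
\end{itemize}

We start by combining the two geometric ingredients. For a vector field $X$ and a function $\psi$, define
\[
\mathcal Q(X,\psi):=-(n-2)\psi^2-2\psi\sca{X}{\nabla\psi}+4\psi\sca{X}{\nu}\sca{\nu}{\nabla\psi}+\sca{X}{\nu}^2\abs{\nabla\psi}^2.
\]

\begin{lemma}\label{lem_key}
Let $u$ be a stable solution of \eqref{eq}, let $X$ be a smooth gradient vector field in $\Omega$, and set $E:=\nabla X-\mathrm{Id}$ and $y:=\sca{X}{\nu}$. Then, for every Lipschitz function $\psi$ with compact support in $\Omega$,
\begin{equation}\label{key}
0\leq\int w^2\big(\mathcal Q(X,\psi)+\mathcal R\big),
\end{equation}
where
\begin{align*}
\mathcal R:={}&\big(2\sca{E\nu}{\nu}+\abs{E\nu}^2-\tr_TE+\sca{X}{\nabla_{E\nu}\nu}-y\sca{\nabla\nu}{E}-y\Ric(\nu,X)\big)\psi^2\\
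&+2y\psi\sca{E\nu}{\nabla\psi}.
\end{align*}
\end{lemma}

\begin{proof}
Since $f\in C^1$, we have $u\in W^{3,q}_{\rm loc}$ for all $q<\infty$, and $\Delta\nabla u=-f'(u)\nabla u+\Ric(\nabla u)$ almost everywhere. We write $\nabla u=w\nu$ and take normal and tangential components. In $\{w>0\}$ this gives
\begin{align}
w\big(\Delta w+f'(u)w\big)&=w^2\big(\abs{\nabla\nu}^2+\Ric(\nu,\nu)\big),\label{normal}\\
\dive(w^2\nabla\nu)&=w^2\big(\Ric(\nu)-\Ric(\nu,\nu)\nu-\abs{\nabla\nu}^2\nu\big).\label{tangential}
\end{align}

The critical set produces no boundary terms in the integrations by parts below. To see this, multiply each test function or vector field by $\sigma_\lambda:=\min\{1,(w/\lambda-1)_+\}$. The function $w\abs{\nabla\nu}\leq\abs{\nabla^2u}$ is locally bounded, and $w\abs{\nabla\sigma_\lambda}\leq2\abs{\nabla^2u}\mathbf 1_{\{\lambda\leq w\leq2\lambda\}}$ tends to zero pointwise as $\lambda\to0$. Thus the extra terms vanish in the limit, by dominated convergence.

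In particular, \eqref{stability} with $\xi=wy\psi\sigma_\lambda$ and \eqref{normal} show that \eqref{SZ} holds for $\eta=y\psi$:
\begin{equation}\label{k1}
\int w^2\big(\abs{\nabla\nu}^2+\Ric(\nu,\nu)\big)y^2\psi^2\leq\int w^2\big(\psi^2\abs{\nabla y}^2+2y\psi\sca{\nabla y}{\nabla\psi}+y^2\abs{\nabla\psi}^2\big).
\end{equation}
Define the vector field $\Gamma$ by $\sca{\Gamma}{V}=\sca{X}{\nabla_V\nu}$. As $E$ is symmetric,
\begin{equation}\label{grady}
\nabla y=\nu+E\nu+\Gamma.
\end{equation}
Testing \eqref{tangential} with $y\psi^2X$, we find that the left-hand side of \eqref{k1} equals
\[
\int w^2\Big\{\sca{\Gamma}{\nabla(y\psi^2)}+\big(H+\sca{\nabla\nu}{E}+\Ric(\nu,X)\big)y\psi^2\Big\}.
\]
We subtract this from the right-hand side of \eqref{k1} and use \eqref{grady}, obtaining
\begin{equation}\label{k2}
\begin{split}
0\leq\int w^2\Big\{&\psi^2\sca{\nu+E\nu}{\nu+E\nu+\Gamma}+2y\psi\sca{\nu+E\nu}{\nabla\psi}+y^2\abs{\nabla\psi}^2\\
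&-\big(H+\sca{\nabla\nu}{E}+\Ric(\nu,X)\big)y\psi^2\Big\}.
\end{split}
\end{equation}

Next, if $Z$ is tangent to the level sets, then \eqref{geometry} gives $\dive(w^2Z)=w^2(\dive_TZ+\sca{Z}{\nabla_\nu\nu})$. The choice $Z=\psi^2(X-y\nu)$ proves \eqref{hardy}, which here reads
\[
\int w^2\psi^2\big(\sca{\Gamma}{\nu}-yH\big)=-\int w^2\big\{(n-1+\tr_TE)\psi^2+2\psi\sca{X-y\nu}{\nabla\psi}\big\}.
\]
Inserting this in \eqref{k2}, we arrive at \eqref{key}.
\end{proof}

The next lemma collects three energy estimates. They are Riemannian versions of estimates in \cite{CFRS,C2}, and they hold in all dimensions and with no condition on the volume.

\begin{lemma}\label{lem_energy}
Let $\Ric\geq-\kappa$ with $0\leq\kappa r^2\leq10^3$, and let $u$ be a stable solution of \eqref{eq} near $\overline B_{2r}$, with $f\geq0$. Then, for all $\tau>0$ and $a\in\R$,
\begin{gather}
r^2\fint_{B_r}w^2\big(\Ric(\nu,\nu)+\kappa\big)+r\fint_{B_r}\abs{\nabla P}+\Big(\fint_{B_r}w^{2n'}\Big)^{1/n'}\leq C\fint_{B_{2r}}w^2,\label{e1}\\
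D(r)\leq\tau D(2r)+C_\tau\frac{r^2}{\abs{B_r}}\int_{B_{2r}\setminus B_r}u_d^2,\label{e2}\\
D(r)\leq C\Big(\fint_{B_{2r}}\abs{u-a}\Big)^2.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $u$ is not constant in $B_2$. Let $\eta=\min\{1,(2-d)_+\}$. By \eqref{SZ},
\[
\int w^2\big(\abs{\nabla\nu}^2+\Ric(\nu,\nu)+\kappa\big)\eta^2\leq C\int_{B_2}w^2.
\]
Together with \eqref{gradP}, this bounds the first two terms in \eqref{e1}. The vector field $w\nabla u$ is $C^1$, and its divergence is $-2f(u)w-w^2H$ in $\{w>0\}$ and zero elsewhere. Hence
\[
2\int f(u)w\eta^2=\int w\sca{\nabla u}{\nabla\eta^2}-\int w^2H\eta^2\leq C\int_{B_2}w^2.
\]
Since $f\geq0$ and $\frac12\nabla w^2=\nabla P-f(u)\nabla u$, we get $\int_{B_1}\abs{\nabla w^2}\leq C\int_{B_2}w^2$. Now (F2) completes the proof of \eqref{e1}.

For $L>0$, let $T(t)=\max\{-L,\min\{t,L\}\}$, and let $\varphi\geq0$ be Lipschitz and supported in $\overline B_2$. We test \eqref{eq} with the nonnegative function $(L-T(u-a))\varphi$ and find
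\begin{equation}\label{low}
\int_{\{\abs{u-a}<L\}}w^2\varphi\leq\int\big(L-T(u-a)\big)\sca{\nabla u}{\nabla\varphi}.
\end{equation}
On the other hand, \eqref{e1} and the inequalities of H\"older and Chebyshev give
\begin{equation}\label{high}
\frac1{\abs{B_1}}\int_{B_1\cap\{\abs{u-a}\geq L\}}w^2\leq C\Big(\frac1L\fint_{B_1}\abs{u-a}\Big)^{1/n}D(2).
\end{equation}

To prove \eqref{e2}, take $\varphi=\eta$, let $a$ be the mean of $u$ in $B_1$, and let $L=\Lambda D(2)^{1/2}$. Adding \eqref{low} and \eqref{high} and using (F2),
\[
D(1)\leq C\Lambda^{-1/n}D(2)+C\Lambda D(2)^{1/2}\frac1{\abs{B_1}}\int_{B_2\setminus B_1}\abs{u_d}.
\]
It remains to choose $\Lambda$ large and to apply the Cauchy--Schwarz and Young inequalities.

To prove \eqref{e3}, take $\varphi$ as in (F4). The right-hand side of \eqref{low} equals $-\int S(u-a)\Delta\varphi$, where $S'=L-T$ and $S(0)=0$. It is therefore at most $CL\int_{B_2}\abs{u-a}$. With $L=\Lambda\fint_{B_2}\abs{u-a}$ and $\Lambda$ large, we obtain
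\begin{equation}\label{e3pre}
D(1)\leq\tau D(2)+C_\tau\Big(\fint_{B_2}\abs{u-a}\Big)^2.
\end{equation}
We absorb the term $\tau D(2)$ by Simon's covering argument \cite{Si}. For $x\in B_2$ let $\ell(x)=(2-d(x))/8$, and set
\[
\mathcal S:=\sup_{x\in B_2}\ell(x)^{2n}D(x,\ell(x))<\infty.
\]
Fix $x$ and write $\ell=\ell(x)$. By (F1), $B_{2\ell}(x)$ is covered by at most $C$ balls $B_{\ell/2}(x_i)$ centered in it. Since $\frac34\ell\leq\ell(x_i)\leq\frac54\ell$, we have $\ell^{2n}D(x,2\ell)\leq C\mathcal S$. Moreover, $\ell^n\fint_{B_{2\ell}(x)}\abs{u-a}\leq C\fint_{B_2}\abs{u-a}$. Thus \eqref{e3pre}, rescaled to $B_{2\ell}(x)$, yields
\[
\mathcal S\leq C\tau\mathcal S+C_\tau\Big(\fint_{B_2}\abs{u-a}\Big)^2.
\]
We choose $\tau$ small. Since $D(1)\leq C\mathcal S$ by another covering, \eqref{e3} follows.
\end{proof}

We now turn to the function $P$. The primitive $F$ must be chosen so that $P$ dominates $w^2$ and, at the same time, is controlled in mean by the Dirichlet energy. This is possible at every scale where $D$ does not already decay.

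\begin{lemma}\label{lem_P}
Let $n\geq3$ and $\Ric\geq-1$. Let $u$ be a stable solution of \eqref{eq} near $\overline B_{32}$, with $f\geq0$, such that
\begin{equation}\label{doubling}
D(32)=1\qquad\text{and}\qquad D(1)\geq1/2.
\end{equation}
Set $m:=\min_{\overline B_4}u$ and $F(t):=\int_m^tf$. Then $w^2\leq2P$ in $B_4$ and, for every $0<s<1/\sqrt{n-1}$,
\begin{equation}\label{Pbound}
\fint_{B_2}\Big(P^{1+s}+\big|\nabla P^{\frac{1+s}2}\big|^2+P^sw^2\abs{\nabla\nu}^2\Big)\leq C_s.
\end{equation}
\end{lemma}

\begin{proof}
In $B_4$ we have $F(u)\geq0$, which is the first assertion.

We claim that the set $U:=B_{16}\cap\{u<m\}$ satisfies $\abs{U}\geq c\abs{B_{16}}$. Let $m':=\min_{\overline B_8}u$. By \eqref{e3} and the weak Harnack inequality for $u-m'$,
\[
\frac12\leq D(1)\leq C\Big(\fint_{B_4}(u-m')\Big)^2\leq C(m-m')^2.
\]
The function $\varphi:=(m-u)_+$ is subharmonic and vanishes in $B_4$. Hence (F1) and (F2) give $\fint_{B_{16}}\varphi^{n'}\leq C$, and then (F3) and H\"older's inequality give
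\[
c\leq m-m'=\sup_{B_8}\varphi\leq C\fint_{B_{16}}\varphi\leq C\big(\abs{U}/\abs{B_{16}}\big)^{1/n}.
\]
This proves the claim.

Let $\overline P$ be the mean of $P$ in $B_{16}$. From \eqref{e1} and (F2) we get $\fint_{B_{16}}|P-\overline P|^{n'}\leq C$. In $U$ we have $F(u)\leq0$, and so $\overline P\leq|P-\overline P|+w^2/2$ there. Averaging over $U$, we see that $\overline P\leq C$. As $P\geq0$ in $B_4$, it follows that
\begin{equation}\label{Pstart}
\fint_{B_4}P^{n'}\leq C.
\end{equation}

Now let $0<s<1/\sqrt{n-1}$ and $P_\lambda:=P+\lambda$, with $\lambda>0$. By \eqref{gradP} and $w^2\leq2P$, in $B_4$ we have
\[
w^2\big|\nabla P_\lambda^{s/2}\big|^2\leq s^2(n-1)P_\lambda^sw^2\abs{\nabla\nu}^2,\qquad
\big|\nabla P_\lambda^{\frac{1+s}2}\big|^2\leq CP_\lambda^sw^2\abs{\nabla\nu}^2.
\]
We use \eqref{SZ} with $\eta=P_\lambda^{s/2}\zeta$, where $\zeta$ is Lipschitz and supported in $B_4$. Since $s^2(n-1)<1$, the term containing $\nabla P_\lambda^{s/2}$ can be absorbed in the left-hand side. Letting $\lambda\to0$, we get
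\begin{equation}\label{Pcacc}
\int\Big(\big|\nabla P^{\frac{1+s}2}\big|^2+P^sw^2\abs{\nabla\nu}^2\Big)\zeta^2\leq C_s\int P^{1+s}\big(\abs{\nabla\zeta}^2+\zeta^2\big).
\end{equation}
Therefore, a bound for the mean of $P^{1+s}$ in a ball gives a bound for the mean of $\abs{\nabla P^{1+s}}$ in a smaller concentric ball. By (F2), it also bounds the mean of $P^{(1+s)n'}$ there. Starting from \eqref{Pstart}, finitely many such steps give $\fint_{B_3}P^{1+s}\leq C_s$ for any given $s<1/\sqrt{n-1}$. A last application of \eqref{Pcacc} proves \eqref{Pbound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_decay}]
The main point is the following claim. There exist $\delta\in(0,1/2]$ and an integer $J\geq4$, depending only on $n$, such that if
\begin{equation}\label{conical}
\Ric\geq-\delta,\qquad\abs{B_2}\geq(1-\delta)2^n\abs{B_1},
\end{equation}
and $u$ is a stable solution near $\overline B_{32}$, then
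\begin{equation}\label{claim}
D(t)\leq\tfrac12D(32)\qquad\text{for some }t\in\{1,2^{-1},\dots,2^{-J}\}.
\end{equation}
To prove it we may assume \eqref{doubling}, since otherwise $t=1$ works after normalizing $u$. Let $P$ be as in Lemma \ref{lem_P}.

\smallskip
\textbf{Step 1. The test function.} By Lemma \ref{lem_field} in Appendix \ref{appendix}, there is a smooth gradient vector field $X$ in $B_1$ such that $\abs{X}\leq C$ in $B_{1/2}$ and
\begin{equation}\label{Xbound}
\fint_{B_{1/2}}\Big(\abs{X-d\nabla d}^2+\abs{E}^2+\Ric(X,X)+\delta\abs{X}^2\Big)\leq C\delta^{1/2}.
\end{equation}
For $\rho\in[2^{-J},1/4]$ and $K\geq1$, we apply Lemma \ref{lem_key} with $\psi=\psi_0\chi$, where
\[
\psi_0:=\max\{d,\rho\}^{-\frac{n-2}2}\min\{1,(2-4d)_+\},\qquad\chi:=\min\{1,(2-P/K)_+\}.
\]
Note that $\psi_0+\abs{\nabla\psi_0}\leq C_J$. Moreover, by $w^2\leq2P$ and \eqref{gradP}, in $B_1$ we have
\begin{equation}\label{chi}
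w^2\leq4K\quad\text{where }\chi>0,\qquad\abs{\nabla\chi}\leq C\abs{\nabla\nu}\mathbf 1_{\{P>K\}}\quad\text{a.e.\ in }\{w>0\}.
\end{equation}

\smallskip
\textbf{Step 2. The errors.} From the definition of $\mathcal Q$ and \eqref{chi},
\[
\abs{\mathcal Q(X,\psi)-\mathcal Q(d\nabla d,\psi_0)}\leq C_J\Big(\chi^2\abs{X-d\nabla d}+\big(1+\abs{\nabla\nu}^2\big)\mathbf 1_{\{P>K\}}\Big)
\]
in $B_{1/2}$. By \eqref{Pbound} with $s_0:=1/(n-1)$,
\[
\int_{B_1\cap\{P>K\}}w^2\big(1+\abs{\nabla\nu}^2\big)\leq CK^{-s_0}\abs{B_1}.
\]
Using also \eqref{Xbound} and \eqref{chi}, we deduce that
\begin{equation}\label{err1}
\int w^2\abs{\mathcal Q(X,\psi)-\mathcal Q(d\nabla d,\psi_0)}\leq C_J\big(K^{-s_0}+K\delta^{1/4}\big)\abs{B_1}.
\end{equation}

The remainder in \eqref{key} vanishes outside $B_{1/2}$ and satisfies
\[
\abs{\mathcal R}\leq C_J\,\chi\Big(\abs{E}+\abs{E}^2+\abs{E}\abs{\nabla\nu}+\abs{\Ric(\nu,X)}\Big).
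\]
Since the form $\Ric+\delta g$ is nonnegative,
\[
\abs{\Ric(\nu,X)}\leq\big(\Ric(\nu,\nu)+\delta\big)^{1/2}\big(\Ric(X,X)+\delta\abs{X}^2\big)^{1/2}+\delta\abs{X}.
\]
By \eqref{SZ}, the means of $w^2\abs{\nabla\nu}^2$ and of $w^2(\Ric(\nu,\nu)+\delta)$ in $B_1$ are at most $C$. Hence \eqref{Xbound}, \eqref{chi}, and the Cauchy--Schwarz inequality give
\begin{equation}\label{err2}
\int w^2\abs{\mathcal R}\leq C_JK\delta^{1/4}\abs{B_1}.
\end{equation}
Given $J$, we fix $K$ large and then $\delta$ small so that the right-hand sides of \eqref{err1} and \eqref{err2} are at most $\abs{B_1}$.

\smallskip
\textbf{Step 3. Proof of the claim.} A direct computation shows that, almost everywhere,
\[
w^2\mathcal Q(d\nabla d,\psi_0)=
\begin{cases}
-(n-2)\rho^{2-n}w^2&\text{in }B_\rho,\\[1mm]
-\frac14(n-2)(10-n)\,d^{2-n}u_d^2&\text{in }B_{1/4}\setminus B_\rho,
\end{cases}
\]
while $\abs{\mathcal Q(d\nabla d,\psi_0)}\leq C$ in $B_{1/2}\setminus B_{1/4}$. Since $3\leq n\leq9$, we conclude from \eqref{key} and Step 2 that
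\begin{equation}\label{weighted}
\rho^{2-n}\int_{B_\rho}w^2+\int_{B_{1/4}\setminus B_\rho}d^{2-n}u_d^2\leq C\abs{B_1}\qquad\text{for all }\rho\in[2^{-J},1/4],
\end{equation}
with $C$ independent of $J$.

Recall that $\abs{B_t}\geq ct^n\abs{B_1}$ for $t\leq1$. Thus the first term in \eqref{weighted} gives $D(\rho)\leq C$ for all $\rho\in[2^{-J},1/4]$. The second one, with $\rho=2^{-J}$, shows that one of the $J-2$ radii $t\in\{2^{-3},\dots,2^{-J}\}$ satisfies
\[
\frac{t^2}{\abs{B_t}}\int_{B_{2t}\setminus B_t}u_d^2\leq\frac CJ.
\]
For this radius, \eqref{e2} yields $D(t)\leq C\tau+C_\tau/J$. Choosing first $\tau$ and then $J$, we obtain \eqref{claim}.

\smallskip
\textbf{Step 4. Iteration.} We now count the scales where \eqref{conical} fails, as in the quantitative stratification of Cheeger and Naber \cite{CN}. By scaling, let $R=1$ and $\kappa\leq1$. Set $r_j:=2^{-j}$, and call $j\geq0$ \emph{good} if
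\[
(r_j/32)^2\leq\delta\qquad\text{and}\qquad|B_{r_j/16}|\geq(1-\delta)2^n|B_{r_j/32}|.
\]
If $j$ is good, the claim provides an integer $j'\in(j,j+J+5]$ with $D(r_{j'})\leq\frac12D(r_j)$. If it is not, we set $j'=j+1$. In this case $D(r_{j'})\leq C_0D(r_j)$ by (F1), for a dimensional constant $C_0\geq1$.

Let $r\in(r_{i+1},r_i]$, and let $b$ be the number of indices $j\leq i$ that are not good. The first condition above fails for at most $C$ indices. When the second one fails, the nonincreasing function $\Theta(t):=\abs{B_t}/v_\kappa(t)$ satisfies $\Theta(r_j/16)\leq(1-\delta)\Theta(r_j/32)$, because $v_\kappa(2t)\geq2^nv_\kappa(t)$. Therefore
\begin{equation}\label{bad}
(1-\delta)^{-b}\leq C\,\frac{\Theta(r_i/32)}{\Theta(1)}\leq C\,\frac{\abs{B_r}}{r^n\abs{B_1}}.
\end{equation}
Starting from $j=0$, we iterate the map $j\mapsto j'$ and stop at the last index $j_*\leq i$. Then $i-j_*<J+5$, and the number of good steps taken is at least $(j_*-b)/(J+5)$. Hence
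\[
D(r)\leq CD(r_{j_*})\leq C\,2^{-i/(J+5)}(2C_0)^bD(1).
\]
By \eqref{bad}, this is \eqref{decay} with $2\beta=1/(J+5)$ and $N=\log(2C_0)/\abs{\log(1-\delta)}$.
\end{proof}

From now on we set $\e:=\beta/N$, which is smaller than $1$. Proposition \ref{prop_decay} gives decay when volumes grow with exponent at least $n-\e$. In dimension $5$, Lemma \ref{lem_P} takes care of all the smaller exponents.

\begin{proposition}\label{prop_five}
Under the hypotheses of Proposition \ref{prop_decay}, assume that $n=5$. Then $D(r)\leq C(r/R)^{2\gamma}D(R)$ for all $0<r\leq R$, where $C$ and $\gamma>0$ are absolute constants.
\end{proposition}

\begin{proof}
By scaling and iteration, it suffices to find an absolute constant $\theta\in(0,1/2]$ such that $\min\{D(1),D(\theta)\}\leq\frac12D(32)$ whenever $\Ric\geq-1$ and $u$ is a stable solution near $\overline B_{32}$. We take $\theta$ to be a power of $1/2$, and we may assume \eqref{doubling}.

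If $\abs{B_\theta}\leq\theta^{5-\e}\abs{B_1}$, then \eqref{decay} gives
\begin{equation}\label{case1}
D(\theta)\leq C\theta^{2\beta-N\e}D(1)\leq C\theta^\beta.
\end{equation}

Suppose instead that $\abs{B_\theta}>\theta^{5-\e}\abs{B_1}$. For $\theta\leq t\leq1$, taking a geometric mean with weights $2/5$ and $3/5$, we have
\[
\frac{\abs{B_1}}{\abs{B_t}}\leq\min\big\{Ct^{-5},\theta^{\e-5}\big\}\leq Ct^{-2}\theta^{-3+3\e/5}.
\]
Since $1/\sqrt{n-1}=1/2$, we can use Lemma \ref{lem_P} with a fixed $s<1/2$ such that $2(1+s)>3-3\e/5$. The function $G:=P^{(1+s)/2}$ then satisfies
\[
\fint_{B_1}G^2\leq C,\qquad t^2\fint_{B_t}\abs{\nabla G}^2\leq C\theta^{-3+3\e/5}\quad\text{for }\theta\leq t\leq1.
\]
Comparing the means of $G$ in consecutive dyadic balls through (F2), we get $\fint_{B_\theta}G^2\leq C\abs{\log\theta}^2\theta^{-3+3\e/5}$. As $w^2\leq2P$, it follows that
\begin{equation}\label{case2}
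D(\theta)\leq C\theta^2\Big(\abs{\log\theta}^2\theta^{-3+3\e/5}\Big)^{\frac1{1+s}}.
\end{equation}
The right-hand sides of \eqref{case1} and \eqref{case2} tend to zero with $\theta$, and this concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_holder}]
If $n<5$, we regard $u$ as a function on $B_1(o)\times\R^{5-n}$, independent of the new variables. The equation, its stability, and the Ricci bound are preserved. By (F1), the mean of $\abs{u}$ in the unit ball of the product centered at $(o,0)$ is at most $C\fint_{B_1(o)}\abs{u}$. Hence we may assume that $5\leq n\leq9$.

Let $I:=\fint_{B_1(o)}\abs{u}$ and $x\in B_{1/2}(o)$. By \eqref{e3} and (F1), $D(x,1/8)\leq CI^2$. In case (i), (F1) also gives $\abs{B_r(x)}\leq Cr^n$ for $r\leq1$ and $|B_{1/8}(x)|\geq cv$. Thus, Proposition \ref{prop_decay} in case (i) and Proposition \ref{prop_five} in case (ii) yield
\[
D(x,r)\leq Cr^{2\alpha}I^2\qquad\text{for }0<r\leq1/8,
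\]
with $\alpha$ and $C$ as in the statement. Summing the Poincar\'e inequality over dyadic radii, we obtain
\[
\Big|u(x)-\fint_{B_r(x)}u\Big|\leq Cr^\alpha I\qquad\text{for }0<r\leq1/8.
\]
The choice $r=1/8$ shows that $\abs{u}\leq CI$ in $B_{1/2}(o)$. Finally, let $x,x'\in B_{1/2}(o)$ be at distance $r\leq1/16$. Since $B_r(x')\subset B_{2r}(x)$, the means of $u$ in these two balls differ by at most $Cr^\alpha I$, by (F1) and (F2). Hence $\abs{u(x)-u(x')}\leq Cr^\alpha I$, and \eqref{holder} is proved.
\end{proof}

\section{Proof of the Liouville theorem}

When $\Ric\geq0$, the estimates of Section \ref{sec_holder} hold in balls of any radius. We apply them to large balls centered at $o$.

\begin{proof}[Proof of Theorem \ref{thm_liouville}]
Taking a product with $\R^{5-n}$ as before, we may assume that $n\geq5$. For $R\geq1$, let $a:=\min_{\overline B_{4R}}u$. By \eqref{e3} and the weak Harnack inequality,
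\[
D(R)\leq C\Big(\fint_{B_{2R}}(u-a)\Big)^2\leq C\big(u(o)-a\big)^2.
\]
Hence $D(R)=O(R^{2\alpha})$ under \eqref{growth}, and $D(R)$ stays bounded if $u$ is bounded below.

In case (i), let $R_j\to\infty$ be such that $R_j^{\e-n}|B_{R_j}|$ is bounded away from zero. For each fixed $r$, Proposition \ref{prop_decay} gives
\[
D(r)=O\big(R_j^{-2\beta+N\e+2\alpha}\big)=O\big(R_j^{2\alpha-\beta}\big).
\]
If $\alpha<\beta/2$, then $D(r)=0$ for all $r$, and $u$ is constant. Case (ii) follows in the same way from Proposition \ref{prop_five}, provided $\alpha<\gamma$.

In case (iii), suppose that $u$ is not constant. Then $D(R)$ is positive and bounded for large $R$. Consequently, there are radii $R_j\to\infty$ with $D(R_j)\geq\frac12D(32R_j)$. Fix $s\in(0,1/\sqrt{n-1})$ with $k<4+2s$. Lemma \ref{lem_P}, rescaled to $B_{32R_j}$, provides functions $P_j=\frac12w^2+F_j(u)$, with $F_j'=f$, such that $w^2\leq2P_j$ in $B_{2R_j}$ and
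\[
\fint_{B_{2R_j}}P_j=O(R_j^{-2}),\qquad\int_{B_{2R_j}}w^{2+2s}\abs{\nabla\nu}^2=O\big(R_j^{k-4-2s}\big).
\]
The second estimate forces $\nabla\nu=0$ in $\{w>0\}$. By \eqref{gradP}, each $P_j$ is then constant. The first estimate now gives $\sup_{B_{2R_j}}w^2=O(R_j^{-2})$. Thus $w\equiv0$, a contradiction.
\end{proof}

\appendix
\section{}\label{appendix}
Here we construct the vector field used in the proof of Proposition \ref{prop_decay}. The construction is that of Cheeger and Colding \cite{CC}. We include the argument because we need the term $\Ric(X,X)$ in the estimate, and constants that do not depend on $\abs{B_1}$.

\begin{lemma}\label{lem_field}
Assume \eqref{conical} for some $\delta\in(0,1/2]$. Then there exists $h\in C^\infty(B_1)$ such that $X:=\nabla h$ and $E:=\nabla X-\mathrm{Id}$ satisfy \eqref{Xbound} and $\abs{X}\leq C$ in $B_{3/4}$.
\end{lemma}

\begin{proof}
By the Laplacian comparison theorem, the distribution $\mu:=\Delta(d^2/2)-n$ satisfies $\mu\leq C\delta$ in $B_3$. In particular, it is a Radon measure there. By (F1) and \eqref{conical}, we have $\abs{B_t}=(t^n+O(\delta))\abs{B_1}$ for $1\leq t\leq2$. Hence, for $\eta=\min\{1,(2-d)_+\}$,
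\[
\int\eta\,d\mu=\int_{B_2\setminus B_1}d-n\int\eta=2\abs{B_2}-\abs{B_1}-(n+1)\int_1^2\abs{B_t}\,dt=O(\delta)\abs{B_1}.
\]
Since $C\delta-\mu$ is nonnegative, it follows that
\begin{equation}\label{mu}
\abs{\mu}(B_1)\leq C\delta\abs{B_1}.
\end{equation}

As $\abs{B_2}\geq2\abs{B_1}$, (F2) in $B_2$ gives $\int\xi^2\leq C\int\abs{\nabla\xi}^2$ for all $\xi\in W^{1,2}_0(B_1)$. Therefore, there exists $\phi\in W^{1,2}_0(B_1)$ such that
\begin{equation}\label{phi}
\int\sca{\nabla\phi}{\nabla\xi}=\int\big(\sca{d\nabla d}{\nabla\xi}+n\xi\big)\qquad\text{for all }\xi\in W^{1,2}_0(B_1),
\end{equation}
and it satisfies $\fint_{B_1}(\phi^2+\abs{\nabla\phi}^2)\leq C$. The function $h:=d^2/2-\phi$ solves $\Delta h=n$, and so it is smooth in $B_1$. Since $\tr E=0$, Bochner's formula reads
\begin{equation}\label{bochner}
\tfrac12\Delta\abs{X}^2=n+\abs{E}^2+\Ric(X,X).
\end{equation}
In particular $\Delta\abs{X}^2\geq-2\delta\abs{X}^2$, and (F3) gives $\abs{X}\leq C$ in $B_{3/4}$. Consequently $\abs{\nabla\phi}\leq C$ in this ball, and hence $\abs{\phi}\leq C_1$ there for a dimensional constant $C_1$.

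For $\xi\in C_c^\infty(B_1)$, the right-hand side of \eqref{phi} equals $-\int\xi\,d\mu$. By \eqref{mu}, it is at most $C\delta\abs{B_1}\sup\abs{\xi}$, and this bound extends by approximation to all bounded $\xi\in W^{1,2}_0(B_1)$. Taking $\xi=\max\{-C_1,\min\{\phi,C_1\}\}$, we get
\begin{equation}\label{close}
\int_{B_{3/4}}\abs{X-d\nabla d}^2=\int_{B_{3/4}}\abs{\nabla\phi}^2\leq C\delta\abs{B_1}.
\end{equation}

Finally, \eqref{bochner} can be written as $\abs{E}^2+\Ric(X,X)=\frac12\Delta(\abs{X}^2-2h)$, and $\abs{X}^2-2h=\abs{X}^2-d^2+2\phi$. Let $\varphi$ be given by (F4) with $r=1/2$. By \eqref{close},
\[
\int\big(\abs{E}^2+\Ric(X,X)\big)\varphi=\frac12\int\big(\abs{X}^2-d^2\big)\Delta\varphi-\int\sca{\nabla\phi}{\nabla\varphi}\leq C\delta^{1/2}\abs{B_1}.
\]
After adding $\delta\int\abs{X}^2\varphi\leq C\delta\abs{B_1}$, the integrand on the left becomes nonnegative. Together with \eqref{close} and (F1), this proves \eqref{Xbound}.
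\end{proof}

\end{document}
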